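# Critical exponents and logarithmic terms for the Potts model on planar triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the partition function of the ferromagnetic $q$-state Potts model, summed over all planar triangulations with $n$ vertices. We determine its asymptotic behaviour for every real $q\in(0,4]$ and every temperature. The exponent is $5/2$, except at one explicit temperature, where it takes the value predicted by two-dimensional quantum gravity. For $q=4$ there is a logarithmic correction. We also compute the specific heat exponent. To our knowledge, such results had been proved only for $q=2$ and $q=3$, where the generating function is algebraic, and for the trivial value $q=1$. The proof expresses the generating function through Jacobi theta functions and reaches the critical point by the Jacobi transformation. Positivity arguments determine which singularity is dominant.

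## 1. Introduction and main results

A *triangulation* is a rooted planar map whose faces all have degree $3$, loops and multiple edges being allowed. For $q>0$ and $\nu>1$, let

$$Z_n=\sum_{T}\ \sum_{A\subset E(T)}(\nu-1)^{|A|}\,q^{k(A)},$$

where $T$ ranges over triangulations with $n$ vertices, and $k(A)$ is the number of components of the spanning subgraph with edge set $A$. For integer $q$, the inner sum counts colourings of the vertices in $q$ colours, with weight $\nu$ per monochromatic edge. For $q<4$, physicists predict [KPZ, Da, EB, ZJ] that

$$Z_n\sim C\mu^n n^{-\alpha},$$

with $\alpha=5/2$ except at a single value $\nu_c$, where $\alpha$ depends continuously on $q$. This raises three problems:

- Prove that there is exactly one critical value, and locate it.
- Prove the asymptotics at and away from $\nu_c$, including in the marginal case $q=4$.
- Determine the singularity of the free energy $\log\mu$ at $\nu_c$.

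Bernardi and Bousquet-Mélou [BB2] characterised the generating function for every $q$ by a system of differential equations. These problems have nevertheless remained open for general $q$.

### 1.1. A glimpse at the main results

We solve all three problems for $0<q\le4$. Write

$$q=4\cos^2(\pi\theta),\qquad 0\le\theta<\tfrac12,\qquad \kappa=\frac{\tan(\pi\theta)}{\theta},\qquad \gamma=\frac{\theta}{1-\theta},$$

with $\kappa=\pi$ when $\theta=0$, and define

$$\nu_c=1+\Bigl(1+\frac{1+2\theta^2}{3}\,\kappa^2\Bigr)^{-1/2},\qquad \mu_c=\frac{12\,q}{\kappa^2(1-\theta^2)}\Bigl(\frac{\nu_c}{\nu_c-1}\Bigr)^3. \tag{1}$$

**Theorem 1.** *Let $0<q\le4$ and $\nu>1$.*

1. *If $\nu\ne\nu_c$, then $Z_n\sim C\mu^nn^{-5/2}$ for some positive $C$ and $\mu$ depending on $q$ and $\nu$.*
2. *If $\nu=\nu_c$ and $q<4$, then*
$$Z_n\sim\frac{6q(4-q)}{(1-\theta)\,\Gamma(1-\gamma)}\Bigl(\frac{\theta^2(1-\theta^2)}{12}\Bigr)^{\gamma}\,\frac{\mu_c^{\,n-2}}{n^{2+\gamma}}.$$
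3. *If $\nu=\nu_c$ and $q=4$, then $Z_n\sim 96\pi^2\,\dfrac{\mu_c^{\,n-2}}{(n\log n)^2}$.*

**Theorem 2.** *The growth rate $\mu$ is a real-analytic function of $\nu$ on $(1,\nu_c)\cup(\nu_c,\infty)$. There exist $C>0$ and a function $\psi$, analytic at $\nu_c$, such that as $\nu\to\nu_c$,*

$$\psi(\nu)-\log\mu\sim\begin{cases}C\,|\nu-\nu_c|^{\frac{2-2\theta}{1-2\theta}}&\text{if }q<4,\\[2pt] C\,(\nu-\nu_c)^2\big/\log\frac1{|\nu-\nu_c|}&\text{if }q=4.\end{cases}$$

Here are some instances of Theorem 1.

| $q$ | $(\nu_c-1)^{-2}$ | order of $Z_n/\mu_c^n$ at $\nu_c$ |
|---|---|---|
| $1$ | $12$ | $n^{-5/2}$ |
| $2$ | $7$ | $n^{-7/3}$ |
| $(3+\sqrt5)/2$ | $46-18\sqrt5$ | $n^{-9/4}$ |
| $3$ | $47/9$ | $n^{-11/5}$ |
| $4$ | $1+\pi^2/3$ | $(n\log n)^{-2}$ |

The rows $q=2$ and $q=3$ agree with [BB1, AMS, BN]. For $q=1$, the number $1-1/\nu_c=(2\sqrt3-1)/11$ is the bond percolation threshold of [AC], and the constant in part 2 is the classical $\sqrt{6/\pi}$. We do not treat $q>4$ or $\nu<1$.

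Our method comes from the work of Elvey Price, Nessmann and Raschel [ENR] on walks in the quadrant. They write a generating function with theta functions whose nome vanishes at the origin. They then apply the Jacobi transformation $\tau\mapsto-1/\tau$, and the dual nome vanishes at the dominant singularity.

For walks, the dominant singularity is always the point where the elliptic curve degenerates. For the Potts model, this happens only at $\nu_c$. At all other temperatures, one of two square-root singularities occurs first. We show that these two singularities exclude each other, and a connectedness argument then forces the degeneration.

### 1.2. Earlier literature on the Potts model on planar maps

*Matrix integrals.* Boulatov and Kazakov [BK] found the critical behaviour of the Ising model on random maps. For general $q$, critical points and exponents were derived at a physical level of rigour by Daul [Da], Eynard and Bonnet [EB], and Zinn-Justin [ZJ]. The reduction to a boundary value problem solvable by elliptic functions comes from this literature. Lemma 4 is a formal version of the solution of the cubic matrix model in an external field [MS].

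*Functional equations.* Extending Tutte's work on chromatic sums [Tu], Bernardi and Bousquet-Mélou proved that the generating function is differentially algebraic [BB2], and algebraic when $\theta\in(0,\frac12)$ is rational [BB1]. Asymptotics were deduced for $q=2$ in [BB1, AMS], and for $q=3$ by Bousquet-Mélou and Notarantonio [BN]. These are the closest earlier theorems. The limit $q\to0$, which counts spanning forests, is studied in [BC].

*Loop models on general maps.* When face degrees are unrestricted, the Potts model becomes a loop model, which is solved with theta functions in [GJSZ, BBG]. Our cluster decomposition and two-cut problem are analogues of those of Borot, Bouttier and Guitter [BBG]. At the self-dual point of that model, Sheffield's bijection [Sh] is also available; see [BD] for sharp estimates. Triangulations have no self-duality to indicate the critical point.

*Deformation of spectral curves.* The differential equations (13) for the branch points are obtained by a standard argument from the theory of Whitham equations [Kr].

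### 1.3. Notation

We set

$$p=1-\frac1\nu,\qquad\beta=\frac{\nu-1}{q},\qquad\eta=\tan(\pi\theta),\qquad\sigma=p\eta.$$

Thus $1/\beta+q=q/p$ and $q\eta^2=4-q$. We let $p_c=1-1/\nu_c$. Our generating function is

$$G(t)=\sum_n q^{1-n}Z_n\,t^n .$$

A dot denotes a derivative in $t$. We write $P\succeq Q$ when the series $P-Q$ has non-negative coefficients. The $B_k$ are the Bernoulli polynomials, and

$$\vartheta(z|\tau)=2\sum_{n\ge0}(-1)^ne^{i\pi\tau(n+1/2)^2}\sin\bigl((2n+1)z\bigr).$$

## 2. An elliptic solution of the model

### 2.1. Definition of the model and functional equations

Given $(T,A)$, consider the cubic map dual to $T$. Call an edge *dashed* if it crosses an edge of $A$, and *solid* otherwise. A *cluster* is a connected component of the spanning subgraph of solid edges. By Euler's formula there are $k(A)+|A|-n+1$ clusters. Hence $G$ counts rooted cubic maps with solid and dashed edges, with weight $t$ per face, $\beta$ per dashed edge and $q$ per cluster.

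A *$k$-diagram* is defined and weighted in the same way, except that its root vertex has degree $k$, meets only dashed edges, and is not counted as a cluster. Let $m_k$ be the series of $k$-diagrams, with $m_0=t$. A $k$-diagram with $n$ faces has $2n-2-k$ non-root vertices. Therefore $[t^n]m_k$ vanishes for $k>2n-2$, and is at most $C^n$ for some $C$. We write $\langle\cdot\rangle$ for the linear form $y^k\mapsto m_k$.

The *legs* of a cluster are the dashed half-edges attached to it. Let $F(x)=\sum_jF_jx^j$ count clusters rooted at a leg. Each other leg of the root face has weight $x$, and each other face has weight $m_l$ if it contains $l$ legs. Joining the legs of the root face to a new vertex gives $m_{j+1}\succeq q(\beta t)^{j+1}F_j$, so $F$ converges near $(x,t)=(0,0)$. Put $H(x)=x+F(x)$.

**Lemma 3.** *We have*

$$m_{k+1}=\beta\sum_{i+j=k-1}m_im_j+q\beta\,\langle y^kF(y)\rangle, \tag{2}$$

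$$H(x)=x+H(x)^2+\Bigl\langle\frac{H(x)-H(y)}{x-y}\Bigr\rangle, \tag{3}$$

$$G=\frac qp\,\bigl\langle(1-p)y-y^2\bigr\rangle+(1-q)t^2,\qquad G\succeq qF_0m_1. \tag{4}$$

*Proof.* If the root edge of a $(k+1)$-diagram is a loop, it separates two diagrams. Otherwise it leads to a cluster, with $j$ further legs in its root face. Each other face of this cluster contains an arbitrary diagram of the appropriate degree. Erase these diagrams, and contract the cluster and the root edge. What remains is an arbitrary $(k+j)$-diagram. This proves (2).

For (3), delete the root vertex of a cluster and look at its two non-root half-edges. If they lie on no cycle, each is a leg or a bridge to a rooted cluster, which gives $H^2$. If they form a loop, we get $m_0$. Otherwise we are left with a rooted cluster having a second marked leg in its root face. The legs on one side of this mark were enclosed in a face, so this case contributes $\sum_jF_j\sum_{i+l=j-1}x^im_l$.

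Finally, maps with a dashed root edge contribute $(m_2-\beta t^2)/\beta=q\langle yF\rangle$ to $G$. Cutting a solid root edge leaves either two rooted clusters, or one with a second marked leg. Hence

$$G=q\langle yF+F^2\rangle+q\Bigl\langle\!\Bigl\langle\frac{F(x)-F(y)}{x-y}\Bigr\rangle\!\Bigr\rangle,$$

where the double bracket acts on both variables. This implies the inequality in (4). Applying $\langle\cdot\rangle$ to (3) turns the identity into $G=q\bigl(\langle F\rangle-\langle yF\rangle-m_2-t^2\bigr)$. We conclude with (2) for $k=0,1$. ∎

In particular, $F\succeq x^2+t+t^2$ and $m_1\succeq q\beta t^2$.

### 2.2. Parametrisation of the spectral curve

We solve (3) as if the $m_k$ were known, and (2) as if $F$ were known. Define a series $u\succeq0$ without constant term by

$$u=\Bigl\langle\frac1{z(y)}\Bigr\rangle,\qquad\text{where}\quad z(x)=\sqrt{x_0-x},\quad x_0=\tfrac14-u .$$

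**Lemma 4.** *We have*

$$H(x)=\frac12-z(x)-\frac12\Bigl\langle\frac1{z(y)\,(z(x)+z(y))}\Bigr\rangle . \tag{5}$$

*Moreover, $\frac12-z(x)\succeq H(x)$ and $\dot F_0\succeq4u$.*

*Proof.* Write $z=z(x)$. Let $I$ be the bracket in (5) and let $J=\langle1/(z+z(y))\rangle$, so that $zI+J=u$. Define $H$ by (5). Symmetrising the double bracket gives $\langle(H(x)-H(y))/(x-y)\rangle=J-I^2/4$. Equation (3) then reads $(z+I/2)^2+J-I^2/4=\frac14-x$, which is true. Since (3) has only one solution without constant term, (5) follows.

The first inequality holds because $I\succeq0$. For the second, differentiate $H=\frac12-z-(u-J)/(2z)$ in $t$. The terms containing $\dot u$ cancel, and we obtain

$$\dot H=\frac1{2z}\sum_k\dot m_k\,[y^k]\frac1{z+z(y)}.$$

Every term has non-negative coefficients. At $x=0$, the term $k=0$ equals $1/(1-4u)$. ∎

Equation (2) is Tutte's equation for planar maps with a boundary, with weight $t$ per vertex, $\beta$ per edge and $qF_j$ per inner face of degree $j+1$. Its solution is classical; see [BDG] and [Ey, Ch. 3].

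**Lemma 5.** *Let $\xi=\zeta+S+R/\zeta$, where the series $R,S\succeq0$ are defined by*

$$S=q\beta\,[\zeta^0]F(\xi),\qquad R=\beta t+q\beta R\,[\zeta^1]F(\xi). \tag{6}$$

*Put $x_\pm=S\pm2\sqrt R$, $\ W(x)=\sum_km_kx^{-k-1}$ and $M(x)=1-q\beta\,[\zeta^0]\frac{F(x)-F(\xi)}{x-\xi}$. Then, expanding the square root at infinity,*

$$D(x):=\frac qp\,x-qH(x)-2W(x)=\frac{M(x)}\beta\sqrt{(x-x_-)(x-x_+)} . \tag{7}$$

*Furthermore, $m_1$ is a series in $t$ and the $F_j$ with non-negative coefficients, and its partial derivative in $t$ is $S$.*

The last statement gives $\dot m_1\succeq S$. Equation (5) yields a companion to (7):

$$E(x):=1-2H(x)-W(x)=2z(x)N(x),\qquad N(x)=1-\frac12\Bigl\langle\frac1{z(y)(x-y)}\Bigr\rangle. \tag{8}$$

Now introduce three more series with non-negative coefficients,

$$A_0=\tfrac12\langle z(y)^{-3}\rangle,\qquad A_1=q\beta\,[\zeta^0]F'(\xi),\qquad A_2=q\beta\,[\zeta^1]F'(\xi).$$

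We have

$$M_0:=N(x_0)=1-A_0,\qquad M_\pm:=M(x_\pm)=1-A_1\mp\sqrt R\,A_2 .$$

The second formula follows by writing $\xi=S+2\sqrt R\cos\phi$ and integrating by parts in $\phi$.

Call $t>0$ *subcritical* if $u,R,S,A_0,A_1,A_2$ converge at $t$ and

$$x_+<x_0,\qquad M_0>0,\qquad M_+>0. \tag{9}$$

By the implicit function theorem, small values of $t$ are subcritical, locally uniformly in $(q,p)$. By monotonicity, the subcritical values form an interval. It is bounded since $R\succeq\beta t$, and we denote its supremum by $t_c$. The inequalities (9) bound the six series, so these converge at $t_c$ and satisfy the weak form of (9) there. Note that $M_->M_+$.

For $t\le t_c$, all the $m_k$ converge because $A_0$ does, and hence so does $G$. By Lemma 4, $H$ converges for $|x|\le x_0$, with $H(x_0)\le\frac12$. If $x_+<x_0$, the right-hand side of (7) converges absolutely for $x_+<|x|<x_0$. So $W$ converges for $|x|>x_+$, and (7) and (8) are identities between functions.

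By (7), $W$ is then holomorphic off $[x_-,x_+]$, and $\langle\cdot\rangle$ is integration against a continuous density on this segment. By (5), $H$ is holomorphic off $[x_0,\infty)$. Both functions have continuous boundary values. The function $D$ changes sign across the first cut, and $E$ changes sign across the second.

We uniformise by a Weierstrass function with half-periods $\omega>0$ and $\omega'\in i\mathbb R_{>0}$:

$$X:=\tfrac14-x=\wp(v)+d,\qquad d=\tfrac14-\tfrac13(x_0+x_++x_-).$$

The points $x_-,x_+,x_0$ correspond to $v_-=\omega$, $v_+=\omega+\omega'$, $v_0=\omega'$. The strip $0<\Re v<\omega$, taken modulo $2\omega'$, maps conformally onto the complement of the two cuts. Its left side covers $[x_0,\infty]$ and its right side covers $[x_-,x_+]$. As usual, $\wp(v)=v^{-2}+g_2v^2/20+\cdots$.

### 2.3. Explicit expression for the generating function

Assume $q<4$ until Section 2.5. With $\tau=-\omega/\omega'$ and $c=\pi/(2\omega')$, define $\Phi$ and the numbers $b_k$ by

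$$\Phi(v)=c\,\frac{\vartheta'(0|\tau)\,\vartheta(cv+\pi\theta|\tau)}{\vartheta(\pi\theta|\tau)\,\vartheta(cv|\tau)}=\frac1v+\sum_{k\ge1}\frac{i^kb_k}{k!}\,v^{k-1}.$$

This function satisfies

$$\Phi(v+2\omega')=\Phi(v),\qquad\Phi(v+2\omega)=e^{2\pi i\theta}\Phi(v). \tag{10}$$

Modulo periods, its only pole is $0$ and its only zero is $-2\theta\omega'$, which is not a half-period. An entire function satisfying (10) is bounded, hence constant, hence zero. For $j\in\{0,+,-\}$, set

$$\Lambda_j=\frac{-\Phi''(v_j)+i\sigma\Phi'(v_j)}{\sigma\eta\,\Phi(v_j)} .$$

**Proposition 6.** *For $0<t<t_c$,*

$$d=\frac{1-2p}4+\frac{b_2}2-\sigma b_1=\frac{2b_3}{3\sigma}-b_2,\qquad \sigma\eta\,t=\frac{g_2}{10}+\frac{b_4}4-\frac{\sigma b_3}3, \tag{11}$$

$$\dot G=\frac qp\Bigl(\frac{3-4p}{16}-\Bigl(\frac12-p\Bigr)\Bigl(d-\frac{b_2}2\Bigr)-d^2+db_2-\frac{g_2}{10}-\frac{b_4}{24}\Bigr)+2(1-q)t, \tag{12}$$

$$\Lambda_j\,\dot x_j=1,\qquad\Lambda_j^2=U_jM_j^2\qquad(j=0,+,-), \tag{13}$$

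*where*

$$U_0=-\frac{(x_0-x_+)(x_0-x_-)}{(\eta\Phi(v_0))^2},\qquad U_\pm=\frac{(\eta-i)^2R\,(x_0-x_\pm)}{(\beta\eta\Phi(v_\pm))^2}.$$

*Proof.* Let $\ell=(x/p-\frac12)/\eta^2$, $K=\frac12-H-\ell$ and $w=W-2\ell$. Then $D=qK-2w$ and $E=2K-w$. For $0\le\Re v\le\omega$, define

$$\varphi(\pm v)=\frac\sigma2\,(\eta w\pm iE),$$

the right-hand side being evaluated at $x(v)$. The two definitions agree on the imaginary axis, where $w$ is even and $E$ is odd.

On the line $\Re v=\omega$, the reflection $v\mapsto2\omega-v$ fixes $K$ and sends $w$ to $qK-w$. On this line we therefore have

$$\varphi(v-2\omega)=\sigma\Bigl(\frac{\eta+i}2(qK-w)-iK\Bigr)=e^{-2\pi i\theta}\sigma\Bigl(\frac{\eta-i}2\,w+iK\Bigr)=e^{-2\pi i\theta}\varphi(v).$$

By Morera's theorem, $\varphi$ extends to a function satisfying (10) and holomorphic off the period lattice.

As $v\to0$, we have $z\sim1/v$, $X=z^2+u$ and $E/2=z+u/(2z)+O(z^{-3})$. Thus

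$$\varphi=X+i\sigma X^{1/2}-\frac{1-2p}4-\frac{\sigma\eta\,t}{2X}+O(X^{-3/2}),\qquad X^{1/2}=\frac1v+\frac d2v+O(v^3). \tag{14}$$

The function $\varphi+\Phi'-i\sigma\Phi$ is consequently entire, so $\varphi=-\Phi'+i\sigma\Phi$. Comparing the coefficients of $v^0,v^1,v^2$ gives (11).

Next, consider the Jacobian $\Omega=\partial_t\varphi\,\partial_vX-\partial_v\varphi\,\partial_tX$. It is holomorphic off the lattice. It also satisfies (10), since the terms coming from the motion of the periods cancel. It equals $\partial_vX$ times the $t$-derivative of $\varphi$ at fixed $X$, so (14) gives $\Omega=\sigma\eta/v+O(1)$. Hence

$$\Omega=\sigma\eta\,\Phi .$$

At $v_j$ we have $\partial_vX=0$ and $\partial_tX=-\dot x_j$. This proves $\Lambda_j\dot x_j=1$.

Taking odd parts in the same identity gives $\dot W\,dX=(\Phi(v)-\Phi(-v))\,dv$. It follows that

$$\frac{d}{dt}\bigl\langle(\tfrac14-y)^k\bigr\rangle=\operatorname*{Res}_{v=0}X^k\Phi\,dv .$$

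For $k=0,1,2$, the residues are $1$, $\ d-\frac{b_2}2$ and $d^2-db_2+\frac{g_2}{10}+\frac{b_4}{24}$. Together with (4), this proves (12).

It remains to compute $\varphi'(v_j)=\sigma\eta\Phi(v_j)\Lambda_j$. Near $v_0$, the function $\varphi-i\sigma zN$ is holomorphic in $x$. Near $v_\pm$, so is $\varphi+\sigma(\eta-i)D/4$. We use (7), (8) and $\frac12\wp''(v_j)=\prod_{k\ne j}(x_j-x_k)$ to obtain

$$\varphi'(v_0)^2=-\sigma^2M_0^2(x_0-x_+)(x_0-x_-),\qquad\varphi'(v_\pm)^2=\sigma^2(\eta-i)^2\beta^{-2}M_\pm^2R\,(x_0-x_\pm).$$

This completes the proof of (13). ∎

**Remark 7.** The periods are locally holomorphic functions of $(x_0,x_+,x_-)$ as long as these three complex numbers are distinct. So are $d$, $g_2$, $b_k$, $\Lambda_j$ and $U_j$. Since $16R=(x_+-x_-)^2$, the $U_j$ do not vanish.

### 2.4. Effect of the Jacobi transformation

As $t\to0$, the points $x_\pm$ merge and the nome $e^{i\pi\tau}$ tends to $0$. We need the opposite regime, where $x_+$ meets $x_0$. Put

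$$\hat\tau=-\frac1\tau,\qquad L=-2\pi i\hat\tau,\qquad h=\frac\pi\omega,\qquad s=\frac{p\kappa}h,$$

so that $\sigma=h\theta s$ and the dual nome is $e^{-L/2}$. If $x_0-x_+\to0$ while $x_0-x_-$ stays in a compact subset of $(0,\infty)$, then $L\to\infty$ and $h\sim2\sqrt{x_0-x_-}$.

The Jacobi transformation gives the first equality below, and Kronecker's expansion the second:

$$\Phi(v)=\frac h2e^{ih\theta v}\,\frac{\vartheta'(0|\hat\tau)\,\vartheta(\frac{hv}2+\pi\theta\hat\tau|\hat\tau)}{\vartheta(\pi\theta\hat\tau|\hat\tau)\,\vartheta(\frac{hv}2|\hat\tau)}=\frac{ih\,e^{ih\theta v}}{e^{ihv}-1}-ih\sum_{n\in\mathbb Z}a(\lambda)e^{ih\lambda v}.$$

Here $|\Im v|<2|\omega'|$, and from now on

$$\lambda=n+\theta,\qquad a(\lambda)=\frac{\operatorname{sgn}\lambda}{e^{|\lambda|L}-1},\qquad a_0=\theta\,a(\theta).$$

One can check the expansion directly. It is the sum of the translates of its first term by $2\omega'\mathbb Z$, so it satisfies (10) and has the same poles and residues as $\Phi$. We deduce

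$$b_k=h^k\Bigl(B_k(\theta)-k\sum_n\lambda^{k-1}a(\lambda)\Bigr),\qquad \Phi(\omega'+y)=-ih\sum_n\frac{e^{ih\lambda y}}{2\sinh(\lambda L/2)}. \tag{15}$$

We also have the classical formula $g_2=h^4\bigl(\frac1{12}+20\sum_{n\ge1}n^3a(n)\bigr)$.

Substitute these series into (11) and into the definition of $\Lambda_j$, and isolate the terms $n=0$. We get

$$\frac{1-2p}{4p^2\kappa^2}=f(s)+a_0\frac{(s-1)(2-s)}{s^3}+r_1, \tag{16}$$

$$\frac t{p^3\kappa^2}=g(s)+a_0\frac{s-1}{s^4}+r_2, \tag{17}$$

$$\Lambda_j=\frac p{s^2}\cdot\frac{1-s+r_3}{1+r_4}\qquad(j=0,+). \tag{18}$$

The main terms are

$$f(s)=\frac{(1-\theta)(1-2\theta)}{3s^3}-\frac{3B_2(\theta)}{2s^2}+\frac{\theta B_1(\theta)}s,\qquad g(s)=\frac{(1-\theta)^2}{4s^4}-\frac{(1-\theta)(1-2\theta)}{6s^3}.$$

They satisfy

$$f(1)=\frac{1+2\theta^2}{12},\quad g(1)=\frac{1-\theta^2}{12},\quad f'(1)=g'(1)=-\frac{1-\theta}2,\quad g''(1)-f''(1)=\frac12 . \tag{19}$$

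With $\epsilon=1$ for $j=0$ and $\epsilon=-1$ for $j=+$, the remainders are

$$r_1=-\frac1{\theta s^3}\sum_{n\ne0}a(\lambda)(\lambda-\theta s)(2\lambda-\theta s),\qquad r_2=\frac1{\theta^2s^4}\sum_{n\neq0}\bigl(n^3a(n)-\lambda^2(\lambda-\theta s)a(\lambda)\bigr),$$

$$r_3=\frac{\sinh(\theta L/2)}{\theta^2}\sum_{n\ne0}\frac{\epsilon^n\lambda(\lambda-\theta s)}{\sinh(\lambda L/2)},\qquad r_4=\sinh(\theta L/2)\sum_{n\ne0}\frac{\epsilon^n}{\sinh(\lambda L/2)} .$$

### 2.5. The limit $q\to4$

The function $\Phi-c/\eta$ is holomorphic in $\theta$ at $0$, with value $c\,\vartheta'(cv|\tau)/\vartheta(cv|\tau)$. The second derivative of this value is $-\wp'(v)$, which vanishes at each $v_j$. Moreover $\eta\Phi\to c\ne0$. Thus $\Lambda_j$, $U_j$, $\sigma b_1$ and the $b_k$ with $k\ge2$ extend holomorphically to $\theta=0$, and Remark 7 still applies to them.

Next, $a_0\to1/L$ and $r_4\to0$. In $r_1,r_2,r_3$, group the terms $n$ and $-n$. They form symmetric difference quotients in $\theta$, of order one, two and one respectively. The limits are

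$$r_1=-\frac2{s^3}\sum_{n\ge1}\partial_\theta\bigl[a(\lambda)(\lambda-\theta s)(2\lambda-\theta s)\bigr],\qquad r_2=-\frac1{s^4}\sum_{n\ge1}\partial_\theta^2\bigl[\lambda^2(\lambda-\theta s)a(\lambda)\bigr],$$

$$r_3=L\sum_{n\ge1}\epsilon^n\,\partial_\theta\Bigl[\frac{\lambda(\lambda-\theta s)}{\sinh(\lambda L/2)}\Bigr],$$

with all derivatives taken at $\theta=0$.

For fixed $p$ and small $t$, our series and their $t$-derivatives are continuous in $q$. Hence the first formula for $d$ in (11), as well as (12), (13) and (16)–(18), hold for $q=4$ and small $t$. They extend to $(0,t_c)$ by analyticity. **From now on, $0<q\le4$.**

Let $\Re L\to\infty$ with $\Im L$ bounded. Then $a_0,r_1,\dots,r_4$ tend to $0$, uniformly for $s$ in compact subsets of $\mathbb C\setminus\{0\}$. The sums are dominated by the term $n=-1$ when $\theta>0$, and by the term $n=1$ when $\theta=0$. If in addition $s\to1$, we obtain the following equivalents:

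$$\begin{array}{c|cccc}
&a_0&r_1&r_2&r_3\\\hline
\theta>0&\theta e^{-\theta L}&\frac{2-\theta}\theta e^{-(1-\theta)L}&-\frac{(1-\theta)^2}{\theta^2}e^{-(1-\theta)L}&-\epsilon\frac{1-\theta}{\theta^2}e^{-(1/2-\theta)L}\\[3pt]
\theta=0&1/L&4Le^{-L}&-L^2e^{-L}&-\epsilon L^2e^{-L/2}
\end{array} \tag{20}$$

## 3. The phase diagram

### 3.1. The dominant singularity

The following two lemmas rest on the positivity of our series. They are proved in Appendix A.

**Lemma 8.** *The function $G$ continues analytically to every point $t\neq t_c$ of the circle $|t|=t_c$. The value $t_c$ is not subcritical.*

**Lemma 9.** *Suppose that $x_+<x_0$ at $t=t_c$. Then exactly one of $M_0$ and $M_+$ vanishes at $t_c$. If it is $M_0$, then $p<1/2$. If it is $M_+$, then $p>q/24$.*

For $j\in\{0,+\}$, let $\mathcal P_j$ be the set of $p\in(0,1)$ such that $x_+<x_0$ and $M_j=0$ at $t_c$. These two sets are disjoint. For $p$ outside their union, $x_+=x_0$ at $t_c$.

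### 3.2. Series expansion when the curve remains smooth

**Proposition 10.** *Each set $\mathcal P_j$ is open, and $t_c$ is an analytic function of $p$ on it. For $p\in\mathcal P_j$, the function $\dot G$ is holomorphic in $\sqrt{1-t/t_c}$ near $t_c$, and*

$$\dot G=c_0-c_1\sqrt{1-t/t_c}+O(1-t/t_c),\qquad c_1>0 .$$

*Proof.* The function $x_j$ is strictly monotone in $t$, so we may take it as the independent variable. Then (13) becomes

$$\frac{dt}{dx_j}=\Lambda_j,\qquad\frac{dx_k}{dx_j}=\frac{\Lambda_j}{\Lambda_k}\quad(k\ne j). \tag{21}$$

For $k\ne j$ we have $M_k>0$, and so $\Lambda_k\ne0$, on all of $(0,t_c]$. The system (21) is therefore holomorphic along the trajectory, including at its endpoint. Its solution extends holomorphically through $x_j^c=x_j(t_c)$, where $\Lambda_j$ vanishes.

We claim that this zero is simple. We have $A_0\succeq\frac t2(\frac14-u)^{-3/2}$. Since $F\succeq x^2$, we also have $A_1\succeq2q\beta S$ and $A_2\succeq2q\beta$. In either case $j=0$ or $j=+$, it follows that

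$$M_j(t)=M_j(t)-M_j(t_c)\ge C\,|x_j(t)-x_j^c|$$

for some $C>0$ and all $t<t_c$ close to $t_c$. By (13), this proves the claim.

Thus $t-t_c$ has a double zero as a function of $x_j$. The three branch points are therefore holomorphic in $\sqrt{1-t/t_c}$, and by (12) so is $\dot G$.

To see that $c_1>0$, it suffices to show that $\ddot G\to+\infty$ as $t\uparrow t_c$. If $j=0$, then $\dot u\to\infty$, and $\ddot F_0\ge4\dot u$ by Lemma 4. If $j=+$, then $\dot x_+\to\infty$ while $\dot x_-$ stays bounded, so $\ddot m_1\ge\dot S\to\infty$. In both cases we conclude with $G\succeq qF_0m_1$.

Finally, start (21) at a small fixed value of $t$. The initial data and the system depend analytically on $p$. After a small change of $p$, the function $\Lambda_j$ still has a first zero along the trajectory, and this zero is simple. Up to that point the branch points remain distinct and the other $\Lambda_k$ do not vanish. By (13) and Lemma 8, this zero occurs at the new value of $t_c$. This proves that $\mathcal P_j$ is open and that $t_c$ is analytic. ∎

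### 3.3. Location of the critical temperature

**Proposition 11.** *We have $\mathcal P_0=(0,p_c)$ and $\mathcal P_+=(p_c,1)$. For $p=p_c$, we have $t_c=q/\mu_c$, and $(s,L)\to(1,\infty)$ as $t\uparrow t_c$.*

*Proof.* Let $p\notin\mathcal P_0\cup\mathcal P_+$. As $t\uparrow t_c$, we have $x_0-x_+\to0$, while $x_+-x_-=4\sqrt R$ has a positive limit. Hence $L\to\infty$, and $s$ tends to some $s_*\in(0,\infty)$.

By (18), both $\Lambda_0$ and $\Lambda_+$ tend to $p(1-s_*)/s_*^2$. But $x_0$ decreases and $x_+$ increases, so (13) gives $\Lambda_0<0<\Lambda_+$. Therefore $s_*=1$. Passing to the limit in (16) and (17) yields

$$\frac{1-2p}{4p^2\kappa^2}=\frac{1+2\theta^2}{12},\qquad t_c=\frac{p^3\kappa^2(1-\theta^2)}{12}. \tag{22}$$

Since $(1-2p)/p^2=(\nu-1)^{-2}-1$, these equations say that $p=p_c$ and $t_c=q/\mu_c$.

So the disjoint open sets $\mathcal P_0$ and $\mathcal P_+$ cover $(0,1)\setminus\{p_c\}$. By Lemma 9, the first contains all small $p$ and the second contains all $p$ close to $1$. By connectedness, they contain $(0,p_c)$ and $(p_c,1)$ respectively. As they are open and disjoint, neither contains $p_c$. ∎

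### 3.4. Series expansion at the critical point

Let $p=p_c$. We now allow $L$ to be complex, with $\Re L$ large and $|\Im L|<4\pi$.

The left-hand side of (16) equals $f(1)$, and $f'(1)\ne0$. By Rouché's theorem, (16) has a unique solution $s=s(L)$ near $1$. This solution is holomorphic, and $f'(1)(s-1)\sim-r_1$. Define $t(L)$ by (17). Since $g'(1)=f'(1)$,

$$\frac{t-t_c}{p^3\kappa^2}=r_2-r_1\,(1+o(1)).$$

By (20) and (22), this gives

$$1-\frac t{t_c}\sim\begin{cases}\dfrac{12}{\theta^2(1-\theta^2)}\,e^{-(1-\theta)L}&\text{if }\theta>0,\\[8pt]12\,L^2e^{-L}&\text{if }\theta=0.\end{cases} \tag{23}$$

By Cauchy's estimates, the derivative of $-\log(1-t(L)/t_c)$ tends to $1-\theta$ on $|\Im L|\le3\pi$. This function is therefore injective there for large $\Re L$. Since $3\pi(1-\theta)>\pi$, its image contains all numbers with large real part and imaginary part in $(-\pi,\pi)$. Hence $L$ is a holomorphic function of $t$ in a neighbourhood of $t_c$ slit along $[t_c,\infty)$.

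By Proposition 11, for real $t<t_c$ close to $t_c$, these values of $s$ and $L$ are the actual parameters of the model. So (12), with $d$ given by the first formula in (11), continues $\dot G$ to the slit neighbourhood.

Let $h_c=p\kappa$. Up to errors $O(L^2e^{-(1-\theta)L})$, we have $t=t_c$, $s=1$, $g_2=h_c^4/12$ and, by (11), (15) and (22),

$$b_2=h_c^2\bigl(B_2(\theta)-2a_0\bigr),\qquad b_4=h_c^4\bigl(B_4(\theta)-4\theta^2a_0\bigr),\qquad d=h_c^2\,\frac{1-2\theta^2}6 .$$

The term $a_0$ is absent from $d$ because it comes with a factor $s-1$. By (22), $\frac12-p=h_c^2(1+2\theta^2)/6$. The coefficient of $a_0$ in (12) is therefore

$$-\frac qp\,h_c^2\Bigl(\frac12-p+2d-\frac{h_c^2\theta^2}6\Bigr)=-\frac qp\,h_c^4\,\frac{1-\theta^2}2=-6q\kappa^2t_c .$$

We have shown that, for some constant $c_0$,

$$\dot G=c_0-6q\kappa^2t_c\,a_0+O\bigl(L^2e^{-(1-\theta)L}\bigr). \tag{24}$$

*Proof of Theorem 1.* By Lemma 8 and the local continuations above, $\dot G$ is analytic in a $\Delta$-domain at $t_c$, for every $p$. We may therefore apply the transfer theorems of [FS, Ch. VI]. Recall that $Z_n=q^{n-1}[t^n]G$.

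For $p\ne p_c$, Propositions 10 and 11 give part 1, with $\mu=q/t_c$.

For $p=p_c$ and $\theta>0$, the estimates (20), (23) and (24) give

$$\dot G-c_0\sim-6q\kappa^2\theta\,t_c\Bigl(\frac{\theta^2(1-\theta^2)}{12}\Bigr)^\gamma\Bigl(1-\frac t{t_c}\Bigr)^\gamma,\qquad 0<\gamma<1 .$$

Part 2 follows, since $-1/\Gamma(-\gamma)=\gamma/\Gamma(1-\gamma)$ and $q\kappa^2\theta\gamma=(4-q)/(1-\theta)$.

For $p=p_c$ and $\theta=0$, we have $a_0=1/L$. We differentiate (24) in $L$, using Cauchy's estimates for the error term. Since $dt/dL\sim t_c-t$,

$$\ddot G\sim24\pi^2\Bigl(1-\frac t{t_c}\Bigr)^{-1}\Bigl(\log\frac1{1-t/t_c}\Bigr)^{-2}.$$

This gives part 3. ∎

## 4. Order of the phase transition

We now prove Theorem 2. Analyticity away from $\nu_c$ follows from Propositions 10 and 11. For $p\ne p_c$, we evaluate $s$ and $L$ at $t=t_c(p)$, and put $\delta=s-1$.

We first show that $L\to\infty$ and $\delta\to0$ as $p\to p_c$. Fix $t_1<t_c(p_c)$. By continuous dependence in (13) and by Lemma 8, the value $t_1$ remains subcritical for $p$ near $p_c$, and the branch points at $t_1$ vary continuously. The gap $x_0-x_+$ decreases with $t$, and can be made arbitrarily small by the choice of $t_1$. So the gap at $t_c(p)$ tends to $0$.

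Since $\beta t_1\le R\le1/64$, it follows that $L\to\infty$ and that $s$ stays in a compact subset of $(0,\infty)$. Now $\Lambda_j=0$ for $j=0$ or $j=+$, so (18) gives

$$\delta=r_3\to0 .$$

Let $P$ be the left-hand side of (16). It is analytic in $\nu$, with non-zero derivative. By (20) we have $r_1=o(\delta)$, so $P-f(1)\sim f'(1)\delta$. Hence $\delta$ is asymptotic to a non-zero multiple of $\nu-\nu_c$.

Let $\chi=g\circ f^{-1}$, which is analytic near $f(1)$. By (19),

$$\chi'(f(s))=\frac{g'(s)}{f'(s)}=1-\frac\delta{1-\theta}+O(\delta^2).$$

We expand $\chi(P)$ around $f(s)$ using (16), and subtract the result from (17). Since $(2-s)s^{-3}=(1-\delta^2)s^{-4}$, the terms of order $a_0\delta$ cancel, leaving

$$\frac{t_c}{p^3\kappa^2}-\chi(P)=\frac{a_0\delta^2}{1-\theta}\,(1+o(1))+r_2-r_1\,(1+o(1)).$$

If $\theta>0$, then by (20) the right-hand side is equivalent to

$$\Bigl(\frac{1-\theta}{\theta^3}-\frac1{\theta^2}\Bigr)e^{-(1-\theta)L}\sim\frac{1-2\theta}{\theta^3}\Bigl(\frac{\theta^2|\delta|}{1-\theta}\Bigr)^{\frac{2-2\theta}{1-2\theta}}.$$

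If $\theta=0$, it is equivalent to $\delta^2/L$, and $L\sim2\log(1/|\delta|)$. Theorem 2 follows, with $\psi=\log q-\log\bigl(p^3\kappa^2\chi(P)\bigr)$. ∎

**Remark.** For $q=2$ the exponent is $3$, which is the third-order transition of [BK]. For $q=3$ it is $5/2$. When the exponent is an even integer, Theorem 2 does not assert that $\mu$ is singular at $\nu_c$. For instance, the exponent is $4$ for $q=1$, where $\mu=12\sqrt3\,\nu^3$.

## Appendix A. Proof of Lemmas 8 and 9

*Proof of Lemma 8.* In each of $u$, $A_0$ and $A_1$, the coefficients of $t$ and $t^2$ are positive. Indeed, $u\succeq2t+4tu$, $\ A_0\succeq4t+24tu$ and $A_1\succeq2q\beta S\succeq2(q\beta)^2F_0$. For $|t|\le t_c$ with $t\ne t_c$, the triangle inequality and the weak form of (9) thus give

$$|u|+|S|+2|R|^{1/2}<\tfrac14,\qquad|A_0|<1,\qquad|A_1|+|R|^{1/2}|A_2|<1 .$$

The series $[\zeta^1]F(\xi)$ converges at $t_c$, since by (6) it is bounded by $1/(q\beta)$. Equation (6) then shows that $R\ne0$ for $0<|t|\le t_c$.

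So at every point of the closed disc other than $0$ and $t_c$, the three branch points are distinct and the three $M_j$ are non-zero.

Let $t_*\ne t_c$ lie on the circle. Continue (12) and (13) along a path in the punctured open disc that tends to $t_*$. The branch points converge to three distinct values. At these values the $\Lambda_j$ are holomorphic and, by (13), non-zero. By Cauchy's existence theorem, the solution of $\dot x_j=1/\Lambda_j$ extends holomorphically through $t_*$. By (12), so does $\dot G$.

If $t_c$ were subcritical, the same argument would extend the $x_j$ through $t_c$, and then the $M_j$ by (13). The series $u,R,S,A_0,A_1,A_2$ would then be analytic at $t_c$. By Pringsheim's theorem they would converge beyond $t_c$, and the strict inequalities (9) would persist. This contradicts the definition of $t_c$. ∎

*Proof of Lemma 9.* We work at $t=t_c$. By Lemma 8, at least one of $M_0$ and $M_+$ vanishes.

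On the interval $(x_+,x_0]$, the function $M$ is strictly decreasing and $N$ is strictly increasing. This is because $1-M$ and $1-N$ are non-constant series with non-negative coefficients, in $x$ and in $1/x$ respectively. Moreover, (7) and (8) give

$$D(x)-2E(x)=\frac qp\,x+(4-q)H(x)-2, \tag{25}$$

and this function is strictly increasing because $q\le4$. Note also that $D(x_+)=0$ and $E(x_0)=0$.

Suppose that $M_0=N(x_0)=0$. On $(x_+,x_0)$, the function $N$ is then negative and increasing, while $z$ is positive and decreasing. So $E=2zN$ is increasing. By (25), $D$ is strictly increasing, hence positive on $(x_+,x_0]$. By (7), $M$ is positive there, and so $M_+>0$. Evaluating (25) at $x_0\le\frac14$, where $H\le\frac12$, we get

$$0<D(x_0)\le\frac q{4p}-\frac q2 .$$

Thus $p<1/2$.

Suppose now that $M_+=0$. Then $M(x_0)<0$, so $D(x_0)<0$, and (25) gives $qx_0/p<2$. As series in $y$, we have $x_0\,z(y)^{-3}\succeq z(y)^{-1}$. Since the $m_k$ are non-negative,

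$$\tfrac14-x_0=u\le2x_0A_0\le2x_0 .$$

Hence $x_0\ge1/12$, and $p>q/24$. ∎
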